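\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,bm}
\usepackage{algorithm,algorithmic}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\Lag}{\mathcal{L}}

\title{Factoring nonnegative matrices without separability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives an approximation algorithm for nonnegative matrix factorization (NMF) that makes no assumption about the data. Given a nonnegative $f\times n$ matrix with unit row sums, it returns a factorization with $O(r/\epsilon^2)$ topics whose average $\ell_1$ row error is within $\epsilon$ of the best attainable with $r$ topics. With $O(r\epsilon^{-2}\log f)$ topics, the same holds for the worst row. For fixed $\epsilon$, the running time is nearly linear in the size of the data, times $r^{O(\log r)}$. This factor drops to $r^{O(\log s)}$ if the benchmark mixes at most $s\ge2$ topics in each row, so the algorithm is polynomial for bounded $s$. The main idea is that any topic can be replaced by an entrywise median of a few rescaled rows of the data. This lets us generate the columns of a linear program over all rank-one matrices. Two lower bounds complement the algorithm. The problem is NP-hard if almost no extra topics are allowed, and, unless 3-SAT can be solved in randomized time $2^{m^{1-\Omega(1)}}$, the general guarantee requires quasi-polynomial time.
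\end{abstract}

\section{Introduction}

Nonnegative matrix factorization (NMF) expresses the rows of a data matrix as mixtures of a few nonnegative vectors, called topics. It is a standard tool for text, images and spectra, and it is usually computed by local search with no guarantee on the fit.

Theory has offered two alternatives. The first is to solve the problem for all inputs. NMF is NP-hard~\cite{Vav}, and the general algorithms of Arora, Ge, Kannan and Moitra (AGKM)~\cite{AGKM} and of Moitra~\cite{Moi} take time exponential in the number $r$ of topics. This includes the algorithm of AGKM for approximate factorization. The second alternative is to restrict the data. The best-known restriction is \emph{separability}, which requires every topic to appear among the rows. Separable matrices can be factored in polynomial time~\cite{AGKM}, and Bittorf, Recht, R\'e and Tropp~\cite{BRRT} showed that one linear program finds the topics. Arora, Ge and Moitra~\cite{AGM} asked whether efficient algorithms need such a hypothesis.

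The present work shows that a good fit requires no hypothesis, provided we may use somewhat more topics than the benchmark. For every nonnegative matrix and every fixed $\epsilon$, we compute a factorization with $O(r)$ topics whose $\ell_1$ error is within $\epsilon$ of the best error with $r$ topics. The running time depends on $r$ only through a factor $r^{O(\log r)}$. The data may be arbitrarily noisy, the topics may be linearly dependent, and the best factorization need not be unique. If the benchmark uses a bounded number of topics in each row, as when each document treats a few subjects, then the running time is polynomial. We know of no earlier algorithm with such a guarantee whose running time is subexponential in $r$.

We also show that both concessions are necessary. With only $(1+c)r$ topics, the problem is NP-hard for a small constant $c$, even if each row mixes two topics exactly. With dense mixtures, no algorithm attains our guarantee in time $\operatorname{poly}(fn)\cdot r^{(\log r)^{0.49}}$, under a hypothesis on the complexity of 3-SAT. Thus approximate NMF with extra topics has quasi-polynomial complexity.

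\section{Approximate Factorizations and the Role of Separability}

{\bf Notation.} We write $\bm X_{i\cdot}$ for the $i$th row of a matrix $\bm X$, $\nnz(\bm X)$ for the number of nonzero entries, and $\|\bm X\|_1$ for the sum of the absolute values of the entries. Minima of matrices are entrywise. Logarithms are natural.

Let $\bm X$ be a nonnegative $f\times n$ matrix whose rows sum to one. A \emph{factorization with $r$ topics} is a product $\bm{FW}$ of nonnegative matrices of sizes $f\times r$ and $r\times n$. Equivalently, it is a sum of $r$ \emph{atoms}, that is, nonnegative matrices of rank at most one. For a probability vector $\bm p$ on the rows, we measure error by
\[
\|\bm\Delta\|_{\infty,1}=\max_i\|\bm\Delta_{i\cdot}\|_1
\qquad\text{and}\qquad
\|\bm\Delta\|_{\bm p,1}=\sum_i p_i\|\bm\Delta_{i\cdot}\|_1 .
\]
The first is the norm used in~\cite{BRRT}. The second covers the relative entrywise $\ell_1$ error of an arbitrary nonnegative matrix: normalize its nonzero rows and take $\bm p$ proportional to the original row sums. For joint probability tables, that error is twice the total variation distance.

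\begin{definition}
For $1\le s\le r$, let $\mathcal F(r,s)$ be the set of factorizations $\bm{FW}$ with $r$ topics in which each row of $\bm F$ has at most $s$ nonzero entries. Put
\[
\opt_\infty(r,s)=\min_{\bm Y\in\mathcal F(r,s)}\|\bm X-\bm Y\|_{\infty,1},
\qquad
\opt_{\bm p}(r,s)=\min_{\bm Y\in\mathcal F(r,s)}\|\bm X-\bm Y\|_{\bm p,1}.
\]
\end{definition}

The choice $s=r$ is unrestricted NMF. We may scale the rows of $\bm W$ to sum to one. We may then assume that each row of $\bm F$ sums to at most two, because a heavier row has larger error than the zero row. So the minima are attained, and $\opt_{\bm p}\le\opt_\infty\le1$.

A factorization is \emph{separable} if $\bm F$ contains the $r\times r$ identity as a submatrix. The following result is typical of what this hypothesis provides.

\begin{theorem}[Bittorf et al.~\cite{BRRT}]\label{thm:brrt}
Suppose that $\|\bm X-\bm Y\|_{\infty,1}\le\eta$, where $\bm Y$ has unit row sums and a separable factorization with $r$ topics. Suppose that each topic has $\ell_1$ distance at least $\alpha$ from the convex hull of the others, and that every other row of $\bm Y$ has distance at least $d_0$ from each topic. If $\eta<\min\{\alpha d_0,\alpha^2\}/(9(r+1))$, then linear programming finds a factorization with $r$ topics and $(\infty,1)$-error at most $2\eta$.
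\end{theorem}

Theorem~\ref{thm:brrt} needs a nearly pure row for each topic, well-separated topics, and noise of order $1/r$. If one of these fails, it gives no bound. For general matrices, AGKM~\cite{AGKM} find a factorization with $r$ topics and relative Frobenius error $O(\eta^{1/2}r^{1/4})$ whenever error $\eta$ is attainable. That method takes time $2^{\operatorname{poly}(r\log(1/\eta))}\operatorname{poly}(f,n)$, and its bound is informative only for $\eta\lesssim r^{-1/2}$. We seek a guarantee for every matrix and every noise level, without the exponential cost.

\section{Main Theoretical Results: NMF without Assumptions}

We begin with a relaxation. For a finitely supported distribution $\lambda$ on atoms, put $\bm Y=r\,\E_\lambda[\bm A]$ and $\bm Z=r\,\E_\lambda[\min(\bm A,\bm X)]$, and consider
\begin{equation}\label{eq:lp}
\operatorname*{minimize}_\lambda\quad\max_i\sum_j\big(X_{ij}+Y_{ij}-2\min\{X_{ij},Z_{ij}\}\big).
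\end{equation}
Both $\bm Y$ and $\bm Z$ are linear in $\lambda$, so~\eqref{eq:lp} is a linear program with one variable for each atom. Its objective is at least $\|\bm X-\bm Y\|_{\infty,1}$, with equality when $\lambda$ is uniform on $r$ atoms. Because each atom is truncated at $\bm X$, the program has nearly optimal solutions of small support. The difficulty is to find the useful atoms among infinitely many.

The observation that makes this possible is a substitute for separability. In a separable matrix, each topic equals one row. In an arbitrary matrix, each topic can be replaced, with little loss in the linear program, by a weighted entrywise median of $O(\epsilon^{-2}\log(2s/\epsilon))$ rescaled rows. The median need not be close to the topic that it replaces. It only has to be as useful, which is why we need no uniqueness or conditioning.

\begin{theorem}\label{thm:main}
Let $\bm X$ be any nonnegative $f\times n$ matrix whose rows sum to one, let $1\le s\le r$, and let $0<\epsilon<1$. With probability at least $0.99$, Algorithm~\ref{alg:main} returns
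\begin{enumerate}
\item[(a)] in its worst-row mode, a factorization with $O(r\epsilon^{-2}\log 2f)$ topics such that
\[\|\bm X-\hat{\bm F}\hat{\bm W}\|_{\infty,1}\le\opt_\infty(r,s)+\epsilon;\]
\item[(b)] given any weights $\bm p$, a factorization with $O(r\epsilon^{-2})$ topics such that
\[\|\bm X-\hat{\bm F}\hat{\bm W}\|_{\bm p,1}\le\opt_{\bm p}(r,s)+\epsilon.\]
\end{enumerate}
In both cases the number of arithmetic operations is at most
\[
\nnz(\bm X)\cdot\log^2(2f)\cdot(2r/\epsilon)^{O(\epsilon^{-2}\log(2s/\epsilon))}.
\]
\end{theorem}

The theorem has a consequence for learning. Let $\bm P$ be a distribution on $[n]\times[n]$ that is a mixture of $r$ product distributions, as in probabilistic latent semantic analysis. Jain and Orlitsky~\cite{JO} estimate $\bm P$ to $\ell_1$ error $O(\epsilon)$, in polynomial time and with high probability, from a nearly optimal number $O(nr\epsilon^{-2}\log^2(2r/\epsilon))$ of samples. Their estimate does not come as a mixture. Set its negative entries to zero, apply part~(b), and normalize. The result is an explicit mixture of $O(r/\epsilon^2)$ product distributions within $O(\epsilon)$ of $\bm P$, found in quasi-polynomial time without anchor words.

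\subsection{Limits to Improvement}

The extra topics cannot be removed, even where Theorem~\ref{thm:main} gives polynomial time.

\begin{theorem}\label{thm:np}
There is a constant $c>0$ for which it is NP-hard, given $\bm X$ and $r$, to distinguish between the following cases.
\begin{enumerate}
\item[(Yes)] $\bm X\in\mathcal F(r,2)$.
\item[(No)] Every factorization with at most $(1+c)r$ topics has average $\ell_1$ row error greater than $c$.
\end{enumerate}
\end{theorem}

The next result shows that the running time cannot be made polynomial for $s=r$. It uses the randomized form of the \emph{Almost-Exponential Time Hypothesis}~\cite{Man}: for no $c>0$ can a bounded-error algorithm decide 3-SAT formulas with $m$ clauses in time $2^{O(m^{1-c})}$. (We do not assume the Exponential Time Hypothesis, whose refutation is reported in~\cite{Man}.)

\begin{theorem}\label{thm:quasi}
Assume this hypothesis. Fix $0<\epsilon<1/2$, $1/2\le\gamma<1$ and $1<\kappa<2-\gamma$, and write $N=fn$. No randomized algorithm with running time $\exp((\log N)^\kappa)$ can distinguish, given $\bm X$, $\bm p$ and $r$, between the following cases.
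\begin{enumerate}
\item[(Yes)] $\opt_\infty(r,r)\le\epsilon$.
\item[(No)] Every factorization $\bm Y$ with at most $r\exp((\log N)^\gamma)$ topics has $\|\bm X-\bm Y\|_{\bm p,1}\ge1-\epsilon$.
\end{enumerate}
\end{theorem}

In the second case, no such factorization does much better than the zero matrix. For $\epsilon=1/4$ and $\gamma=1/2$, either guarantee of Theorem~\ref{thm:main} separates the two cases, and we may assume $r\le N$. So, for fixed $\epsilon\le 1/4$ and up to factors polynomial in $N$, the time needed to meet these guarantees lies between $\exp((\log r)^{3/2-o(1)})$ and $\exp(O(\log^2r))$. The appendix contains the proofs of all three theorems.

\subsection{Related Work}

The linear program of~\cite{BRRT} was made more robust by Gillis and Luce~\cite{GL}. Other work weakens separability to conditions such as subset separability~\cite{GZ} or sufficient scattering~\cite{HSS,BGS}. These results identify the true topics under a structural hypothesis. Theorem~\ref{thm:main} controls the fit instead, and it also applies when the topics are not identifiable. Minimizing the entrywise $\ell_1$ error exactly is NP-hard already for one topic~\cite{SDVG}.

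The closest algorithmic results also accept extra terms in return for having no assumptions. They are due to Bhaskara, Suresh and Zadimoghaddam~\cite{BSZ}, Bhaskara and Lattanzi~\cite{BL}, and Van Buskirk, Raichel and Ruozzi~\cite{VRR}. Their benchmarks take topics from an explicit list, such as the rows of the data. Ours ranges over all nonnegative topics.

The program~\eqref{eq:lp} is a noise-tolerant relative of the self-scaled bound of Fawzi and Parrilo~\cite{FP}. Kol, Moran, Shpilka and Yehudayoff~\cite{KMSY} related another approximate nonnegative rank to an exponentially large linear program. Guessing a small sample and responding optimally to it is a standard device for dense problems~\cite{AKK,FS,AIM}. Here the matrix may be sparse, the payoff is nonlinear, and the loss must be proportional to the mass of the atom; Lemma~\ref{lem:median} handles these points. The regret bounds that we use are from~\cite{Zin,AHK}.

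Theorem~\ref{thm:np} makes a gadget of Jiang and Ravikumar~\cite{JR} robust to noise. Theorem~\ref{thm:quasi} uses birthday repetition~\cite{AIM}. Its entropy argument draws on Braverman, Ko, Rubinstein and Weinstein~\cite{BKRW}, and its second-order gap on Manurangsi~\cite{Man}. To turn one large rectangle into a whole factorization, we use local simulation, as in zero-knowledge PCPs~\cite{DFKNS,KPT}, and Wyner's random covering argument~\cite{Wyn}. Bruno and Vaccaro~\cite{BV} showed that the related Wyner common information is NP-hard to compute to inverse-polynomial accuracy.

\section{An Incremental Algorithm for the Linear Program}

We solve~\eqref{eq:lp} by dual ascent, adding one topic in each round. The dual variables are a probability vector $\bm p$ and a matrix $\bm G\in[0,1]^{f\times n}$, stored on the support of $\bm X$. For a nonnegative row vector $\bm y$ and an atom $\bm A$, define the scores
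\[
\Psi_i(\bm y)=\sum_j\big(2G_{ij}\min\{y_j,X_{ij}\}-y_j\big),
\qquad
\Psi(\bm A)=\sum_ip_i\Psi_i(\bm A_{i\cdot}).
\]
The Lagrangian of row $i$ is
\[
\Lag_i(\bm A,\bm G)=c_i-r\,\Psi_i(\bm A_{i\cdot}),\qquad\text{where } c_i=2\sum_jG_{ij}X_{ij}-1 .
\]
Fix the parameters
\[
\delta=\frac\epsilon{20},\qquad
t=\Big\lceil\frac{\log(4s/\delta^2)}{2\delta^2}\Big\rceil,\qquad
\Gamma=\Big\{\frac\delta s,\frac{2\delta}s,\frac{3\delta}s,\dots\Big\}\cap(0,2].
\]
Given rows $i_1,\dots,i_t$ and scales $\alpha_1,\dots,\alpha_t\in\Gamma$, their \emph{weighted median} is the vector $\hat{\bm v}$ with entries
\begin{equation}\label{eq:median}
\hat v_j=\sup\Big\{w>0:\ \frac1t\sum_{l=1}^tG_{i_lj}\,\one[X_{i_lj}>\alpha_lw]>\frac12+\delta\Big\},
\end{equation}
where $\sup\emptyset=0$. Algorithm~\ref{alg:price} tries many such medians and keeps the best one. Algorithm~\ref{alg:main} calls it in each of $R$ rounds, where $R=\lceil3r\delta^{-2}\log(ef)\rceil$ in mode~(a) and $R=\lceil r\delta^{-2}\rceil$ in mode~(b).

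\begin{algorithm}[ht]
\caption{Finding an Atom from Medians of Rows}\label{alg:price}
\begin{algorithmic}[1]
\REQUIRE The matrix $\bm X$ and dual variables $\bm p,\bm G$.
\FOR{$\lceil2(4rs/\delta^2)^t\log(100R)\rceil$ independent trials}
\STATE Draw $i_1,\dots,i_t$ from $\bm p$ and $\alpha_1,\dots,\alpha_t$ uniformly from $\Gamma$, all independently.
\STATE Compute $\hat{\bm v}$ from~\eqref{eq:median}.
\STATE For every row $i$, choose $\hat a_i\in\Gamma\cup\{0\}$ to maximize $\Psi_i(\hat a_i\hat{\bm v})$.
\ENDFOR
\RETURN the atom $\hat{\bm a}\hat{\bm v}^T$ with the largest score $\Psi$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Approximate NMF by Dual Ascent}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE $\bm X,r,s,\epsilon$ and, in mode~(b), weights $\bm p$.
\STATE Set $\bm G=\bm0$. In mode~(a), let $\bm p$ be uniform.
\FOR{$\tau=1,\dots,R$}
\STATE Get an atom $\bm A^\tau$ from Algorithm~\ref{alg:price}, and put $\Lag_i^\tau=\Lag_i(\bm A^\tau,\bm G)$.
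\STATE Wherever $X_{ij}>0$, add $\frac\delta r\big(1-r\min\{A^\tau_{ij}/X_{ij},1\}\big)$ to $G_{ij}$ and clip to $[0,1]$.
\STATE In mode~(a), multiply each $p_i$ by $1-\delta(1-\Lag_i^\tau)/(r+2)$ and renormalize.
\ENDFOR
\RETURN the factorization $\hat{\bm F}\hat{\bm W}=\frac rR\sum_\tau\bm A^\tau$, which has $R$ topics.
\end{algorithmic}
\end{algorithm}

\subsection{Topics from a Known List}

If the benchmark takes its topics from a known list of probability vectors, we can try each member of the list as $\hat{\bm v}$ instead of sampling. The analysis is unchanged, except that Lemma~\ref{lem:median} is not needed, and the algorithm becomes deterministic and polynomial in all parameters. For example, let $\bm X$ be within $\eta$ of a separable matrix as in Theorem~\ref{thm:brrt}. Then some $r$ rows of $\bm X$ achieve error $2\eta$, so we can find $O(r\epsilon^{-2}\log2f)$ rows that achieve error $2\eta+\epsilon$. This needs no condition on $\alpha$, $d_0$ or $\eta$.

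\section{Discussion}

For fixed accuracy in the entrywise $\ell_1$ norm, a constant factor more topics reduces NMF from an NP-hard problem to a quasi-polynomial one, and to a polynomial one for sparse mixtures. The contribution is theoretical. The constant in our exponent is large, and we report no experiments. Three questions remain open. The first is to close the gap between the exponents $3/2$ and $2$. The second is whether polynomial time suffices when $\operatorname{poly}(r)$ topics are allowed. The third is whether Theorem~\ref{thm:main} has an analogue for the Frobenius norm.

\appendix

\section{Proofs for the Algorithm}

Fix dual variables $\bm p$ and $\bm G$. The first lemma shows that the atoms of a good factorization have a large total score.

\begin{lemma}\label{lem:relax}
If $\bm Y=\sum_k\bm A^{(k)}$ is a sum of atoms, then $c_i-\sum_k\Psi_i(\bm A^{(k)}_{i\cdot})\le\|\bm X_{i\cdot}-\bm Y_{i\cdot}\|_1$ for every $i$.
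\end{lemma}

\begin{proof}
The left side equals
\[
\sum_j\Big(X_{ij}+Y_{ij}-2\Big[(1-G_{ij})X_{ij}+G_{ij}\sum_k\min\{A^{(k)}_{ij},X_{ij}\}\Big]\Big).
\]
The bracket is a convex combination of two numbers that are both at least $\min\{X_{ij},Y_{ij}\}$. Now use $x+y-2\min\{x,y\}=|x-y|$.
\end{proof}

The second lemma is the heart of the argument. It replaces an arbitrary topic by a median of rows, at a loss proportional to the mass of the atom. These masses have a bounded sum, so the total loss does not grow with $r$.

\begin{lemma}\label{lem:median}
Let $\bm a\in(\Gamma\cup\{0\})^f$ have mass $m=\sum_ip_ia_i>0$, and let $\bm v$ be a probability vector. Draw $i_1,\dots,i_t$ independently from the distribution $\pi_i=p_ia_i/m$, put $\alpha_l=a_{i_l}$, and form $\hat{\bm v}$ by~\eqref{eq:median}. With probability at least $1/2$,
\[
\Psi(\bm a\hat{\bm v}^T)\ge\Psi(\bm a\bm v^T)-5\delta m .
\]
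\end{lemma}

\begin{proof}
Give $\Omega=[n]\times(0,\infty)$ the product of counting and Lebesgue measure, written $|\cdot|$. Define
\[
\theta(j,w)=\E_{i\sim\pi}\big[G_{ij}\one[X_{ij}>a_iw]\big]\in[0,1],
\]
and let $\hat\theta(j,w)$ be the corresponding average over the sample. Nonzero entries of $\bm a$ are at least $\delta/s$, so
\begin{equation}\label{eq:theta}
\int_\Omega\theta\le\E_{i\sim\pi}\sum_jX_{ij}/a_i\le s/\delta .
\end{equation}
For any nonnegative vector $\bm u$,
\[
\frac{\Psi(\bm a\bm u^T)}m=\sum_j\E_{i\sim\pi}\big[2G_{ij}\min\{u_j,X_{ij}/a_i\}-u_j\big]=\int_{\{w<u_j\}}(2\theta-1).
\]
For $\bm u=\bm v$, the region of integration has measure one. For $\bm u=\hat{\bm v}$, it equals $\hat V=\{\hat\theta>\frac12+\delta\}$ up to a null set, because $\hat\theta$ is nonincreasing in $w$.

Let $\Omega_+=\{\theta\ge\frac12+2\delta\}$ and $\Omega_-=\{\theta\le\frac12\}$, and let $B=(\Omega_+\setminus\hat V)\cup(\Omega_-\cap\hat V)$. The integrand $2\theta-1$ lies in $[-1,1]$. It is below $4\delta$ outside $\Omega_+$ and positive outside $\Omega_-$. Therefore
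\[
\frac{\Psi(\bm a\bm v^T)}m\le\int_{\Omega_+}(2\theta-1)+4\delta,
\qquad
\frac{\Psi(\bm a\hat{\bm v}^T)}m\ge\int_{\Omega_+}(2\theta-1)-|B| .
\]
It remains to show that $|B|\le\delta$ with probability at least $1/2$.

We claim that each point of $\Omega$ lies in $B$ with probability at most $2\theta e^{-2\delta^2t}$. On $\Omega_+$ this follows from Hoeffding's inequality, since $2\theta\ge1$. If $\theta=0$, it is trivial. If $0<\theta\le\frac12$, put $q=\frac12+\delta$. The Chernoff--Hoeffding bound for $[0,1]$-valued variables gives $\Pr[\hat\theta>q]\le e^{-tD(q\|\theta)}$, where $D$ is the binary relative entropy. Moreover,
\[
D(q\|\theta)=D(q\|\tfrac12)+2\delta\log\frac1{2\theta}+(1-q)\log\frac1{4\theta(1-\theta)}
\ge2\delta^2+2\delta\log\frac1{2\theta}.
\]
The claim follows because $2\delta t\ge1$. By~\eqref{eq:theta} and the choice of $t$, we get $\E|B|\le(2s/\delta)e^{-2\delta^2t}\le\delta/2$. Markov's inequality finishes the proof.
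\end{proof}

Together, the two lemmas show that Algorithm~\ref{alg:price} finds a good response to any dual variables.

\begin{lemma}\label{lem:price}
The atom $\bm A$ returned by Algorithm~\ref{alg:price} satisfies $-1-r\le\Lag_i(\bm A,\bm G)\le1$ for all $i$. With probability at least $1-1/(100R)$,
\[
\sum_ip_i\Lag_i(\bm A,\bm G)\le\opt_{\bm p}(r,s)+12\delta .
\]
\end{lemma}

\begin{proof}
The choice $\hat a_i=0$ is available, so $\Psi_i(\bm A_{i\cdot})\ge0$. Also $\Psi_i(\bm y)\le\sum_j\min\{y_j,X_{ij}\}\le1$ and $|c_i|\le1$. This proves the first assertion.

Take a factorization that attains $\opt=\opt_{\bm p}(r,s)$, in which the topics sum to one and the rows of $\bm F$ sum to at most two. Round the entries of $\bm F$ down to $\Gamma\cup\{0\}$. Each row has at most $s$ nonzero entries, so the error increases by at most $\delta$. We obtain atoms $\bm A^{(1)},\dots,\bm A^{(r)}$ whose masses satisfy $\sum_km_k\le2$. With $c=\sum_ip_ic_i$, Lemma~\ref{lem:relax} gives
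\[
\sum_{k=1}^r\big(\Psi(\bm A^{(k)})-5\delta m_k\big)\ge c-\opt-11\delta .
\]
So one of these atoms, say $\bm a\bm v^T$ with mass $m$, satisfies
\begin{equation}\label{eq:goodatom}
r\big(\Psi(\bm a\bm v^T)-5\delta m\big)\ge c-\opt-11\delta .
\end{equation}
We must show that $r\Psi(\bm A)\ge c-\opt-12\delta$. If $m\le\delta/r$, this follows from~\eqref{eq:goodatom}, because $\Psi(\bm a\bm v^T)\le m$ and $\Psi(\bm A)\ge0$.

Suppose that $m>\delta/r$. Then $\pi_i\le2rp_i/\delta$, and $|\Gamma|\le2s/\delta$. For each $i$ with $a_i>0$, a draw $(i_l,\alpha_l)$ of the algorithm equals $(i,a_i)$ with probability $p_i/|\Gamma|\ge\pi_i\delta^2/(4rs)$. By Lemma~\ref{lem:median}, a trial therefore yields $\Psi(\bm a\hat{\bm v}^T)\ge\Psi(\bm a\bm v^T)-5\delta m$ with probability at least $\frac12(\delta^2/(4rs))^t$. Replacing $\bm a$ by $\hat{\bm a}$ cannot lower the score, so by~\eqref{eq:goodatom} one such trial suffices. All trials fail with probability at most $1/(100R)$.
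\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

With probability at least $0.99$, the conclusion of Lemma~\ref{lem:price} holds in every round. Assume this event. Write $\bm p^\tau,\bm G^\tau$ for the dual variables at the start of round $\tau$, and put
\[
\bm Y=\frac rR\sum_\tau\bm A^\tau,\quad
\bm Z=\frac rR\sum_\tau\min(\bm A^\tau,\bm X),\quad
e_i=\|\bm X_{i\cdot}-\bm Y_{i\cdot}\|_1,\quad
\bar\Lag_i=\frac1R\sum_\tau\Lag_i^\tau .
\]
We first show that
\begin{equation}\label{eq:row}
(1-\delta)e_i\le\bar\Lag_i+3\delta\qquad\text{for every }i.
\end{equation}
Fix $i$, and let $j$ range over the support of $\bm X_{i\cdot}$. Put $b_j^\tau=\min\{A^\tau_{ij}/X_{ij},1\}$ and $z_j^\tau=1-rb_j^\tau$. For any $\bm G$,
\[
\Lag_i(\bm A^\tau,\bm G)=r\|\bm A^\tau_{i\cdot}\|_1-1+2\sum_jX_{ij}G_{ij}z_j^\tau .
\]
Let $G^*_{ij}=\one[Z_{ij}<X_{ij}]$. Since $\bm Z\le\bm Y$,
\[
\frac1R\sum_\tau\Lag_i(\bm A^\tau,\bm G^*)=\|\bm Y_{i\cdot}\|_1-1+2\sum_j(X_{ij}-Z_{ij})_+\ge e_i .
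\]
With $\eta=\delta/r$, the update gives $(G^{\tau+1}_{ij}-G^*_{ij})^2\le(G^\tau_{ij}+\eta z_j^\tau-G^*_{ij})^2$. Expand, sum over $\tau$, and use $(z_j^\tau)^2\le1+r^2b_j^\tau$ to obtain
\[
\sum_\tau(G^*_{ij}-G^\tau_{ij})z_j^\tau\le\frac1{2\eta}+\frac\eta2\sum_\tau(1+r^2b_j^\tau).
\]
Multiply by $2X_{ij}/R$ and sum over $j$. Since $R\ge r/\delta^2$ and $\|\bm Z_{i\cdot}\|_1\le\|\bm Y_{i\cdot}\|_1\le1+e_i$,
\[
e_i-\bar\Lag_i\le\frac1{\eta R}+\eta+\eta r\|\bm Z_{i\cdot}\|_1\le3\delta+\delta e_i .
\]
This proves~\eqref{eq:row}.

In mode~(b), Lemma~\ref{lem:price} gives $\sum_ip_i\bar\Lag_i\le\opt_{\bm p}+12\delta$. By~\eqref{eq:row}, $(1-\delta)\|\bm X-\bm Y\|_{\bm p,1}\le\opt_{\bm p}+15\delta$.

In mode~(a), the numbers $\ell_i^\tau=(1-\Lag_i^\tau)/(r+2)$ lie in $[0,1]$. The multiplicative weights bound~\cite[Theorem~2.1]{AHK} states that, for $\delta\le1/2$ and every $i$,
\[
\sum_\tau\langle\bm p^\tau,\bm\ell^\tau\rangle\le(1+\delta)\sum_\tau\ell_i^\tau+\frac{\log f}\delta .
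\]
Multiply by $(r+2)/R$, and apply Lemma~\ref{lem:price} together with $\opt_{\bm p^\tau}\le\opt_\infty$. This gives
\[
1-\opt_\infty-12\delta\le(1+\delta)(1-\bar\Lag_i)+\delta ,
\]
so $\bar\Lag_i\le\opt_\infty+14\delta$. By~\eqref{eq:row}, $(1-\delta)e_i\le\opt_\infty+17\delta$ for every $i$.

In both modes the optimum is at most one, so the excess error is at most $18\delta/(1-\delta)\le\epsilon$. Each trial costs $\nnz(\bm X)\operatorname{poly}(t,s/\delta)$ operations. Multiplying by the numbers of trials and rounds gives the stated running time. \qed

\section{Proof of Theorem~\ref{thm:np}}

By the PCP theorem and~\cite{PY}, there is a constant $\zeta>0$ for which the following is NP-hard: given a graph $(V,E)$ of bounded degree and $k\le|V|$, decide whether the smallest vertex cover has size at most $k$ or at least $k+\zeta|V|$.

Following~\cite{JR}, we build a zero-one matrix $\bm B$, describing each row by its support. A vertex $u$ has two columns $x_u,y_u$ and one row $\{x_u,y_u\}$. An edge $uv$ has four columns $z_1,\dots,z_4$ of its own and five rows
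\[
\rho_1=\{x_u,z_1,z_2\},\quad \rho_2=\{x_v,z_2,z_3\},\quad \rho_3=\{y_u,z_3,z_4\},\quad \rho_4=\{y_v,z_4,z_1\},\quad \rho_5=\{z_1,\dots,z_4\}.
\]
Each row and column has at most $D=O(1)$ ones, and $\|\bm B\|_1=O(|V|)$. Let $\bm X$ be $\bm B$ with normalized rows, and put $r=|V|+4|E|+k$.

\paragraph{Small vertex covers.} Take a cover of size $k$. Use the topics $\{x_u\},\{y_u\}$ for each $u$ in the cover, and $\{x_u,y_u\}$ for each other $u$. For an edge with $u$ in the cover, use $\{z_1,z_2\},\{z_3,z_4\},\rho_2,\rho_4$; the case of $v$ is symmetric. Every row is a disjoint union of at most two of these $r$ sets, so $\bm X\in\mathcal F(r,2)$.

\paragraph{Large vertex covers.} Suppose that every vertex cover has size at least $k+\zeta|V|$. We claim that covering the ones of $\bm B$ takes at least $r+\zeta|V|$ all-ones rectangles. Assign a rectangle to an edge if it uses one of that edge's $z$ columns. Otherwise its columns lie in one set $\{x_u,y_u\}$, and we assign it to $u$. Every vertex receives a rectangle. If it receives only one, that rectangle has both columns and so meets no edge row.

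The eight ones in rows $\rho_1,\dots,\rho_4$ and columns $z_1,\dots,z_4$ form a cycle, and a rectangle covers at most two of them, which must be consecutive. So an edge receives at least four rectangles. If it receives exactly four, there are two cases.
\begin{itemize}
\item Each covers two ones of the cycle in the same column. Then none uses an $x$ or $y$ column.
\item The $l$th covers two ones of the cycle in row $\rho_l$. Then it contains no other row among $\rho_1,\dots,\rho_4$. To cover $\rho_5$, either the first and third rectangles or the second and fourth must contain $\rho_5$, and those two use no $x$ or $y$ column.
\end{itemize}
In both cases a vertex rectangle must meet a row of this edge, so an endpoint has at least two rectangles. Hence the vertices with at least two rectangles, together with one endpoint of each edge with at least five, form a vertex cover. The claim follows.

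Now suppose that a factorization of $\bm X$ with at most $(1+c)r$ topics has average row error at most $c$. Rescaling its rows gives a factorization $\bm Y$ with $\|\bm B-\bm Y\|_1\le\theta^3\|\bm B\|_1$, where $\theta=(4c)^{1/3}\le1$. Consider a nonzero atom $\bm a\bm v^T$ of $\bm Y$. Let $h=a_{\max}v_{\max}$ be its largest entry, and let $\omega$ be its mass on the zeros of $\bm B$. Its row and column sums are at most $Dh+\omega$. Associate with it the rectangle
\[
\{i:a_i\ge\theta a_{\max}\}\times\{j:v_j\ge\theta v_{\max}\}.
\]
The mass of the atom on ones of $\bm B$ outside this rectangle is at most
\[
\theta D\big(a_{\max}\|\bm v\|_1+v_{\max}\|\bm a\|_1\big)\le2\theta D(Dh+\omega).
\]
If the rectangle contains a zero of $\bm B$, discard it. In that case $\omega\ge\theta^2h$, so the whole mass of the atom on the ones is at most $D(Dh+\omega)\le2D^2\omega/\theta^2$.

Each atom thus puts mass at most $2\theta D^2h+2D^2\omega/\theta^2$ on the ones that the remaining rectangles leave uncovered. Over all atoms, $\sum h\le\|\bm Y\|_1\le2\|\bm B\|_1$ and $\sum\omega\le\theta^3\|\bm B\|_1$. Since $1\le|1-Y_{ij}|+Y_{ij}$, at most $7\theta D^2\|\bm B\|_1$ ones are uncovered. Covering them singly gives a cover by at most $r+cr+7\theta D^2\|\bm B\|_1$ rectangles. For a small enough constant $c$, this is less than $r+\zeta|V|$, a contradiction. \qed

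\section{Proof of Theorem~\ref{thm:quasi}}

Choose $\beta$ with $1/(2-\gamma)<\beta<1/\kappa$ and an integer $L>1/(1-\beta)$. Then $2/3<\beta<1$, and
\begin{equation}\label{eq:beta}
2\beta-1>\max\{\beta\gamma,\ \beta/2,\ 1-\beta\}.
\end{equation}
Constants below may depend on $\beta$, $L$ and $\epsilon$. We will build a matrix that is close to an average of large rectangles when a given formula is satisfiable, and that can be computed without a satisfying assignment. When the formula is unsatisfiable, every useful atom will be much smaller than those rectangles.

\subsection{Independent Sets That Can Be Simulated Locally}

Dinur's theorem~\cite{Din} converts a 3-SAT formula with $m$ clauses, in polynomial time, into one with $m\operatorname{polylog}m$ clauses in which each variable occurs $O(1)$ times. Satisfiable formulas remain satisfiable. Otherwise, every assignment violates a constant fraction of the clauses.

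We rewrite the new formula as affine \emph{conditions} $\phi(\bm x)\ne0$ over $\F_5$. Each variable must differ from $2$, $3$ and $4$, and the sum of the literals of each clause must be nonzero. The constant gap is preserved, because a variable that is not Boolean violates one condition and affects $O(1)$ clauses.

Next, split each variable into $L$ additive shares. For a condition $\phi$, define $\bm y^0\in\F_5^L$ by applying the linear part of $\phi$ to the $l$th shares to get $y^0_l$, and adding the constant term to $y^0_1$. Thus $\sum_ly_l^0=\phi(\bm x)$. Give the condition new variables $\sigma_j\in\F_5$ and $\bm y^j,\bm z^j\in\F_5^L$ for $j\in[L]$, and replace it by the \emph{checks}
\[
(j,l):\ y^j_l=\sigma_jy^{j-1}_l+z^j_l,\qquad
(j):\ \sum_lz^j_l=0,\qquad
(*):\ \sum_ly^L_l=1 .
\]
Together they imply $\sigma_1\cdots\sigma_L\,\phi(\bm x)=1$. So if the formula is unsatisfiable, every assignment fails at least a fraction $\zeta$ of the checks, for a constant $0<\zeta<1$. Let $M=m\operatorname{polylog}m$ be the number of checks. We may assume that $M$ is large.

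An assignment $\bm x$ has a \emph{random encoding} on the conditions that it satisfies. Choose the shares uniformly with the correct sums. For each such condition, choose nonzero $\sigma_1,\dots,\sigma_L$ uniformly with product $\phi(\bm x)^{-1}$, and choose each $\bm z^j$ uniformly with sum zero. These independent choices determine the $\bm y^j$, and all checks of the condition hold.

\begin{lemma}\label{lem:zk}
Fix fewer than $L$ checks. The joint law of the variables that they read is the same for all $\bm x$ that satisfy the conditions to which these checks belong.
\end{lemma}

\begin{proof}
Choose $l$ so that no check of type $(\cdot,l)$ is among them, and $j$ so that no check of type $(j,\cdot)$ or $(j)$ is. We turn an encoding of $\bm x$ into an encoding of $\bm x'$. Add $\bm x'-\bm x$ to the $l$th shares. For each relevant condition, recompute $\bm y^0,\dots,\bm y^{j-1}$; only their $l$th entries change. Multiply $\sigma_j$ by $\phi(\bm x)/\phi(\bm x')$, keep $\bm y^j,\dots,\bm y^L$, and reset $\bm z^j=\bm y^j-\sigma_j\bm y^{j-1}$. The new $\bm z^j$ sums to zero, because $\sigma_1\cdots\sigma_j\phi$ is unchanged. This map is a bijection between equally likely encodings, and it changes no variable that is read.
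\end{proof}

Define a graph $\mathcal G$ on $V=[M]\times[Q]$, for a suitable constant $Q\ge2$. The $Q$ vertices of a check list its satisfying local assignments, each repeated equally often. Two distinct vertices are adjacent if they belong to the same check or disagree on a variable. If the formula is unsatisfiable, no independent set has more than $(1-\zeta)M$ vertices. If it is satisfiable, encode a fixed satisfying assignment, and pick in each check a uniformly random copy of the resulting local assignment. This gives a random independent set $U$ with one vertex in each check.

Call two checks \emph{near} if their conditions coincide or share a variable. Each check is near $O(1)$ others. Call a list of checks, or of vertices, \emph{scattered} if each connected component of its entries under nearness has fewer than $L$ entries. The restrictions of $U$ to different components are independent, since they depend on disjoint random choices.

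Let $k$ be the least even integer above $M^\beta$, and put $k'=(Q-1)k$. For lists $S\in V^k$ and $T\in V^{k'}$, define
\[
\rho(S,T)=\Pr[S\subseteq U,\ T\cap U=\emptyset],\qquad
\rho(S)=\Pr[S\subseteq U],\qquad
\Lambda=M^k\big((Q-1)M\big)^{k'} .
\]
For scattered lists, we can compute these probabilities without a satisfying assignment. They are products over components, and by Lemma~\ref{lem:zk} each factor can be computed from any assignment that satisfies the fewer than $L$ conditions involved. If no such assignment exists, we declare the formula unsatisfiable. For any other unsatisfiable formula, we take this computation as the definition of $\rho$ on scattered lists. Equal or adjacent vertices lie in the same component. So, in all cases, $\rho(S,T)>0$ implies that the pair is \emph{valid}: no two entries of $S$ are adjacent, and $S$ and $T$ have no common entry.

\subsection{An Entropy Bound}

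In this subsection the formula is unsatisfiable. Write $H$ for entropy and $I$ for mutual information, and put $H_0=\frac1k\log\Lambda$. For a distribution $\mu$ on $V$, let $e(\mu)$ be the probability that two independent draws are adjacent.

\begin{lemma}\label{lem:letter}
There are constants $c_0,C>0$ such that all distributions $\mu,\nu$ on $V$ satisfy
\[
H(\mu)+(Q-1)H(\nu)-H_0\le CM\log M\cdot\langle\mu,\nu\rangle+\frac C{M^2}-c_0\,\one\Big[e(\mu)<\frac\zeta{4M}\Big].
\]
\end{lemma}

\begin{proof}
Put $x_v=M\mu(v)$, $y_v=(Q-1)M\nu(v)$ and $g(z)=z-z\log z$. The left side equals $\frac1M\sum_v(g(x_v)+g(y_v)-1)$. By concavity, $g(z)\le uz+e^{-u}$ for all real $u$. Let $\ell=2\log M$. We claim that, for $0\le\sigma\le\frac1{10}$ and $x,y\ge0$,
\begin{equation}\label{eq:point}
g(x)+g(y)-1+\sigma\big(x-\one[x\ge\tfrac12]\big)\le\sigma^2+50(\ell+1)xy+e^{-\ell}.
\end{equation}
If $y\ge\frac1{50}$, use $g(y)\le1$ and $g(x)\le\ell x+e^{-\ell}$. If $x\ge\frac12$, use $g(x)+\sigma x\le e^\sigma\le1+\sigma+\sigma^2$ and $g(y)\le\ell y+e^{-\ell}$. Otherwise the left side is at most $g(\frac12)+g(\frac1{50})-1+\frac1{20}<0$.

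Let $B=\{v:x_v\ge\frac12\}$. Summing~\eqref{eq:point} over $V$ and dividing by $M$ gives
\[
H(\mu)+(Q-1)H(\nu)-H_0\le CM\log M\cdot\langle\mu,\nu\rangle+\frac C{M^2}+Q\sigma^2-\sigma\Big(1-\frac{|B|}M\Big).
\]
If $e(\mu)\ge\zeta/(4M)$, take $\sigma=0$. Otherwise $B$ spans fewer than $\zeta M/2$ edges, since each contributes at least $1/(2M^2)$ to $e(\mu)$. Deleting one endpoint of each leaves an independent set, so $|B|\le(1-\zeta/2)M$. Take $\sigma=\zeta/(10Q)$ and $c_0=\zeta^2/(25Q)$.
\end{proof}

The next lemma accumulates this loss along the two lists.

\begin{lemma}\label{lem:entropy}
If $(S,T)$ is a random valid pair with $I(S;T)\le1$, then
\[
H(S,T)\le\log\Lambda-\Omega(k^2/M)+O\big((M/k)\log M\big).
\]
\end{lemma}

\begin{proof}
Permute the entries of $S$ and of $T$ independently at random. This cannot lower $H(S,T)$ or raise $I(S;T)$, so we may assume that the law is invariant under such permutations.

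For $a\in[k]$ and $b\in[k']$, let $Z_{ab}=(S_{<a},T_{<b})$, and let $\mu_{ab},\nu_{ab}$ be the conditional laws of $S_a$ and $T_b$ given $Z_{ab}$. If two random variables always avoid an event that has probability $q$ under the product of their marginals, then their mutual information is at least $-\log(1-q)\ge q$. Since $S_{a+1}$ also has conditional law $\mu_{ab}$, validity gives
\[
I(S_a;T_b\mid Z_{ab})\ge\E\langle\mu_{ab},\nu_{ab}\rangle,
\qquad
I(S_a;S_{a+1}\mid Z_{ab})\ge\E\,e(\mu_{ab})\quad(a<k).
\]
By the chain rule, $\sum_{a,b}I(S_a;T_b\mid Z_{ab})=I(S;T)\le1$. Define
\[
\Delta_a=\frac1{k'}\sum_b\big[H(S_a\mid Z_{ab})+(Q-1)H(T_b\mid Z_{ab})\big]-H_0,
\qquad
q_a=\frac1{k'}\sum_b\Pr\Big[e(\mu_{ab})<\frac\zeta{4M}\Big].
\]
Lemma~\ref{lem:letter} gives $\Delta_a\le\xi_a-c_0q_a$, for nonnegative numbers $\xi_a$ with sum $\Xi=O((M/k)\log M)$. Also,
\[
H(S_{a+1}\mid Z_{a+1,b})=H(S_a\mid Z_{ab})-I(S_a;S_{a+1}\mid Z_{ab}),
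\qquad
H(T_b\mid Z_{a+1,b})\le H(T_b\mid Z_{ab}),
\]
and so $\Delta_{a+1}\le\Delta_a-(1-q_a)\zeta/(4M)$.

If $\sum_aq_a\ge k/4$, then $\sum_a\Delta_a\le\Xi-c_0k/4$. Otherwise $\Delta_{a+k/2}\le\Delta_a-\zeta k/(16M)$ for each $a\le k/2$, and so $\sum_a\Delta_a\le2\Xi-\zeta k^2/(32M)$. Since $k\le M$, both cases give $\sum_a\Delta_a\le2\Xi-\Omega(k^2/M)$. Finally, by the chain rule,
\[
\log\Lambda+\sum_a\Delta_a=\frac1{k'}\sum_bH(S\mid T_{<b})+\frac1k\sum_aH(T\mid S_{<a})\ge H(S\mid T)+H(T\mid S)\ge H(S,T)-1 .\qedhere
\]
\end{proof}

\subsection{The Reduction}

Put $\lambda=\lceil\sqrt k\log M\rceil$ and $\eta=\epsilon/5$. For a power of two $\theta\le1$, define a matrix with rows $S\in V^k$ and columns $T\in V^{k'}$ by
\[
P_{S,T}=\begin{cases}\rho(S,T)/\Lambda&\text{if $(S,T)$ is scattered and }\theta\le\rho(S,T)\le2^\lambda\theta,\\0&\text{otherwise.}\end{cases}
\]
Delete the zero rows, and then every row $S$ whose sum is below $(1-\eta)\rho(S)/M^k$. Nonzero values of $\rho$ are at least $e^{-O(k)}$, so only $O(k)$ values of $\theta$ can leave any rows. If none gives $\|\bm P\|_1\ge\frac12$, declare the formula unsatisfiable. Otherwise fix such a $\theta$. Let $\bm X$ be $\bm P$ with normalized rows, let $\bm p$ be proportional to the row sums of $\bm P$, and put $r=M/\theta$. The construction takes time $e^{O(k\log M)}$, and $\log N=O(k\log M)$.

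\paragraph{Satisfiable formulas.} We first show that a suitable $\theta$ exists. Draw $U$, and then draw $S\in U^k$ and $T\in(V\setminus U)^{k'}$ uniformly. The law of $(S,T)$ is $\rho/\Lambda$. Its $Qk$ checks form a list $\bm c$ of independent uniform entries, independent of $U$. This list fails to be scattered with probability $O(k^L/M^{L-1})=o(1)$.

Given a scattered $\bm c$, the labels in $[Q]$ are independent across components. So the negative logarithm of their conditional probability is a sum of $O(k)$ independent terms of bounded variance. Its mean is the entropy $h(\bm c)$ of the labels given $\bm c$. For any $\bm c$, changing one entry leaves the joint law of the other labels unchanged, so it changes $h(\bm c)$ by at most $\log Q$. By the Efron--Stein inequality, $h(\bm c)$ has variance $O(k)$.

Since $\lambda/\sqrt k\to\infty$, two applications of Chebyshev's inequality show that some window $[\theta,2^\lambda\theta]$ contains $\rho(S,T)$ with probability $1-o(1)$. For this $\theta$, the matrix $\bm P$ omits only $o(1)$ of the mass of $\rho/\Lambda$ before rows are deleted. Every deleted row had already lost an $\eta$ fraction of its mass $\rho(S)/M^k$, so the deletions remove $o(1)$ more. Hence $\|\bm P\|_1\ge\frac12$.

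Now let $\theta$ be whichever value the reduction chose. Draw independent copies $U_1,\dots,U_r$ of $U$, and put
\[
Y_{S,T}=\frac1{r\Lambda}\sum_{i=1}^r\one[S\subseteq U_i]\,\one[T\cap U_i=\emptyset].
\]
This is a sum of $r$ atoms. Each entry of $\bm Y$ on the support of $\bm P$, and the sum of each undeleted row, is a multiple of a binomial variable with mean at least $r\theta=M$. There are $e^{o(M)}$ such variables. By the Chernoff bound, some outcome puts all of them within a factor $1\pm\eta$ of their means.

Consider a row of $\bm P$ with sum $q$. On its support, $\bm Y$ has error at most $\eta q$. Off its support, $\bm Y$ has mass at most $\frac{1+\eta}{1-\eta}q-(1-\eta)q\le4\eta q$. Dividing each row by $q$ gives $\opt_\infty(r,r)\le5\eta=\epsilon$.

\paragraph{Unsatisfiable formulas.} Suppose that the reduction produces an instance. For an atom $\bm A$, put $w=\|\min(\bm A,\bm P)\|_1$, and call $2w-\|\bm A\|_1$ its \emph{gain}. The gain is at most $w$. If it is positive, draw $(S,T)$ from the distribution $\min(\bm A,\bm P)/w$, which is supported on valid pairs. This distribution is entrywise at most twice the product distribution $\bm A/\|\bm A\|_1$. Mutual information is the least relative entropy to a product distribution, so $I(S;T)\le\log2$. No pair has probability above $2^\lambda\theta/(\Lambda w)$, so $H(S,T)\ge\log(\Lambda w/(2^\lambda\theta))$. Lemma~\ref{lem:entropy} and~\eqref{eq:beta} now give
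\[
w\le\theta\exp\big(\lambda-\Omega(k^2/M)+O((M/k)\log M)\big)=\theta\exp\big(-\Omega(M^{2\beta-1})\big).
\]
For any sum $\bm Y$ of atoms, $\|\bm P-\bm Y\|_1=\|\bm P\|_1+\|\bm Y\|_1-2\|\min(\bm Y,\bm P)\|_1$. By subadditivity of the minimum, this is at least $\|\bm P\|_1$ minus the sum of the gains. If there are at most $r\exp((\log N)^\gamma)$ atoms, then by~\eqref{eq:beta} that sum is at most
\[
M\exp\big(O((k\log M)^\gamma)-\Omega(M^{2\beta-1})\big)=o(1).
\]
Since $\|\bm P\|_1\ge\frac12$, the relative error is at least $1-o(1)$. Rescaling rows shows that every factorization of $\bm X$ with this many topics has $(\bm p,1)$-error at least $1-\epsilon$.

\paragraph{Conclusion.} An algorithm that distinguishes the two cases in time $\exp((\log N)^\kappa)$ would decide the original formula in time $\exp(m^{\beta\kappa}\operatorname{polylog}m)$. Since $\beta\kappa<1$, this contradicts the hypothesis. \qed

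\end{document}
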